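# A criterion for the equidistribution of small points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ballaÿ and Sombra gave a sufficient condition for the equidistribution of small points on a projective variety over a number field, and asked whether it is necessary. We prove that it is, in every dimension and with no positivity assumption on the metrics. In fact it follows from equidistribution at a single Archimedean place, which therefore implies equidistribution at all places. We then verify the condition for classical heights whose essential minimum is unknown. Small points equidistribute on every curve in an abelian variety, for the Faltings height of elliptic curves, and for the Zhang–Zagier height. The extremal sequences in the Schur–Siegel–Smyth trace problem also equidistribute.

## 1. Introduction

Let $X$ be a normal projective variety of dimension $d\ge1$ over a number field $K$. Let $\overline D$ be an adelic $\mathbb R$-divisor on $X$ with $D$ big, and let $\mu(\overline D)$ be the essential minimum of the height $h_{\overline D}$. A sequence $(x_n)$ in $X(\overline K)$ is *small* if it is generic and $h_{\overline D}(x_n)\to\mu(\overline D)$.

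For a place $v$, let $\delta_{x,v}$ be the uniform probability measure on the Galois orbit of $x$ in $X_v^{\rm an}$. Let $\mathcal M_v$ be the set of weak limits of $\delta_{x_n,v}$ along small sequences. We say that $\overline D$ *equidistributes at $v$* if $\delta_{x_n,v}$ converges to the same measure for all small sequences.

### Previous results

Equidistribution was proved by Szpiro, Ullmo and Zhang [SUZ] for abelian varieties and by Bilu [Bi] for tori. Chambert-Loir [CL] treated non-Archimedean places. Yuan [Yu] proved it whenever Zhang's lower bound for $\mu(\overline D)$ is an equality; see also Chen [Ch]. Beyond that case, Burgos Gil, Philippon, Rivera-Letelier and Sombra [BPRS] found a criterion for semipositive toric divisors, which shows that equidistribution can fail. Kühne [Ku] proved it for semiabelian varieties.

Ballaÿ and Sombra [BS] unified these results. Write $\overline D+t$ for $\overline D$ with the constant $t$ added to its Archimedean Green functions. For big $\mathbb R$-divisors put $r(P;B)=\sup\{\lambda: P-\lambda B\text{ is big}\}$. The *inradius* of a big adelic $\mathbb R$-divisor $\overline B$ is
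$$\rho(\overline B)=\sup r(P;B),$$
where $\overline P$ runs over the nef adelic $\mathbb R$-divisors on normal modifications of $X$ with $P$ big and $\overline B-\overline P$ pseudo-effective. They proved that if
$$\liminf_{t\to0^+}\ \frac{t}{\rho(\overline D-\mu(\overline D)+t)}=0,\tag{$*$}$$
then $\mu$ is differentiable at $\overline D$, and hence $\overline D$ equidistributes at every place [BS, Theorem 6.17].

They asked whether differentiability implies $(*)$ and, "more optimistically", whether equidistribution at every place does [BS, Question 6.21]. They proved this under an extra hypothesis that holds for semipositive toric divisors [BS, Proposition 7.17].

As noted in [BMQS], condition $(*)$ is hard to apply, because the essential minimum is rarely known. Recent work describes the possible limit distributions of algebraic points and establishes duality formulas for essential minima [Ba, Sm, Sz, BMQS, QY]. It leaves open whether the minimizing distribution is unique. For the trace problem, uniqueness is known for relaxations with finitely many polynomial constraints [OSS].

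### New results

**Theorem A.** *Let $\overline D$ be any adelic $\mathbb R$-divisor with $D$ big, and let $v$ be an Archimedean place. The following are equivalent.*

1. *$\mathcal M_v$ spans a finite-dimensional space of measures.*
2. *$\overline D$ equidistributes at $v$.*
3. *$\overline D$ equidistributes at every place.*
4. *The essential minimum is differentiable at $\overline D$.*
5. *Condition $(*)$ holds.*
6. *Condition $(*)$ holds with $\lim$ in place of $\liminf$.*

This answers both questions of Ballaÿ and Sombra. When these conditions hold we simply say that $\overline D$ *equidistributes*. The implication (2)⇒(3) is false for non-Archimedean $v$ (Example 4.3).

Let $C_v$ be the space of continuous real functions on $X_v^{\rm an}$ that are invariant under $\mathrm{Gal}(\overline K_v/K_v)$. For $\varphi\in C_v$, let $[\varphi]$ be the zero divisor with Green function $\varphi$ at $v$ and $0$ elsewhere.

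**Corollary B.**

1. *Let $v$ be Archimedean, and let $\mathcal B$ be a separable Banach space continuously and densely embedded in $C_v$. Then $\overline D+[\varphi]$ equidistributes for all $\varphi$ in a dense $G_\delta$ subset of $\mathcal B$.*
2. *If $\pi:X'\to X$ is a generically finite surjective morphism of normal projective varieties, then $\overline D$ equidistributes if and only if $\pi^*\overline D$ does.*

Our second theorem verifies the criterion without computing the essential minimum.

**Theorem C.** *In each case below, and for every place $v$, there is a probability measure $\nu_v$ such that $\delta_{x_n,v}\to\nu_v$ for every sequence of distinct points $x_n$ of the stated kind. In (2)–(5) the ground field is $\mathbb Q$.*

1. *Let $\iota:X\to\mathcal A$ be a nonconstant morphism from a smooth, projective, geometrically connected curve to an abelian variety. Let $\hat h$ be the Néron–Tate height of a symmetric ample line bundle. The $x_n\in X(\overline K)$ have $\hat h(\iota x_n)$ tending to the essential minimum of $\hat h\circ\iota$.*
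2. *The $x_n$ are $j$-invariants of elliptic curves whose stable Faltings height tends to its essential minimum.*
3. *The $x_n\in\overline{\mathbb Q}$ have Zhang–Zagier height $h(x_n)+h(1-x_n)$ tending to its essential minimum.*
4. *The $x_n$ are totally positive algebraic integers with $\operatorname{tr}(x_n)/\deg(x_n)$ tending to its smallest possible limit $\lambda_{\rm SSS}$.*
5. *The $x_n\in\overline{\mathbb Q}$ have all conjugates in $[0,1]$, and $c(x_n)^{-1/\deg x_n}$ tends to the integer Chebyshev constant of $[0,1]$. Here $c(x)>0$ is the leading coefficient of the minimal polynomial of $x$ over $\mathbb Z$.*

Sequences as in (5) exist by Qu and Yang [QY]. We do not identify the measures $\nu_v$, and we do not know whether (1) extends to subvarieties of higher dimension.

### Method

If (6) fails, we construct two functionals on adelic divisors that are comparable on the nef cone, although one has mass on an open set where the other has none. Equidistribution at $v$ would let us approximate continuous functions by logarithms of rational functions, as in the Douglas–Naimark description of extreme measures. A maximum of such logarithms then contradicts comparability. The functionals are globally valued field functionals in the sense of Ben Yaacov and Hrushovski; see [Sz].

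On a curve, the same construction shows that failure forces the existence of an optimal auxiliary function with very rapidly decreasing coefficients. Its derivative is a Borel series, which is quasi-analytic. We exclude it by reflection, or by analytic continuation and a maximum principle involving Calabi's diastasis.

## 2. Preliminaries

We use the conventions of [BS], and the numbering of its revised version. Thus $n_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$, the principal divisor $\widehat{\operatorname{div}}f$ has Green functions $-\log|f|$, and *nef* means semipositive with nonnegative height function. We normalize $dd^c\log|z|=\delta_0$.

Let $\mathbf D$ be the space of adelic $\mathbb R$-divisors on all normal modifications of $X$, each identified with its pullbacks. Write $\overline E\le\overline F$ if $\overline F-\overline E$ is effective. A real number $t$ also denotes the element $\overline 0+t$ of $\mathbf D$. We use the following known facts.

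**(P1)** The function $\mu$ is concave and positively homogeneous on the divisors with big geometric part. For $v$ Archimedean and $\varphi\in C_v$, its one-sided derivative at $\overline D$ along $[\varphi]$ is $n_v\min_{\nu\in\mathcal M_v}\int\varphi\,d\nu$ [BS, Lemma 6.2].

**(P2)** If $D$ is big and $t<\mu(\overline D)$, then $\overline D-t$ is big. In particular $\overline D-t+\widehat{\operatorname{div}}f\ge0$ for some $f\in K(X)^\times\otimes\mathbb Q$ [BS, Theorem 4.19].

**(P3)** Nef divisors are pseudo-effective. The product of $d$ nef divisors and a pseudo-effective one is nonnegative [BS, Lemma 4.15]. Also $(\overline N_1\cdots\overline N_d\cdot 1)=(N_1\cdots N_d)$.

**(P4)** If $\overline B$ is big, there are nef $\overline P_k\in\mathbf D$ with $P_k$ big and $\overline B-\overline P_k$ pseudo-effective, such that
$$(\overline P_k^{d+1})\to\widehat{\rm vol}(\overline B),\qquad(\overline P_k^{d}\cdot\overline B)\to\widehat{\rm vol}(\overline B),\qquad\mu(\overline P_k)\to\mu(\overline B).$$
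They satisfy Zhang's inequality $(\overline P_k^{d+1})\le(d+1)\mu(\overline P_k)(P_k^d)$ [BS, Proposition 5.6, Theorem 4.21].

**(P5)** Let $\overline P$ be nef with $P$ big, and let $\overline E$ be a difference of nef divisors with $(P^{d-1}E)=0$. Then $(\overline P^{d-1}\overline E^2)\le0$. This is the Hodge index theorem of Yuan and Zhang [YZ]. For real coefficients see [Ik, Theorem 2.7(1)] and the approximation in the proof of [BS, Lemma 7.2].

Let $\overline N_1,\overline N_2,\overline N_3$ be nef, and put $e_i=(P^{d-1}N_i)$ and $q_{ij}=(\overline P^{d-1}\overline N_i\overline N_j)$. Then
$$e_3q_{12}\le2e_1q_{23}+2e_2q_{13}.\tag{2.1}$$
Indeed, by adding $\varepsilon\overline P$ we may assume $e_i>0$, and by scaling that $e_i=1$. Now apply (P5) to $\overline N_1+\overline N_2-2\overline N_3$ and use $q_{ii}\ge0$.

Fix a projective embedding of $X$. Let $\overline H$ be a hyperplane section with the Fubini–Study metrics at the Archimedean places and the standard metrics elsewhere. For $v$ Archimedean put $\operatorname{dist}(x,y)=\|x\wedge y\|/(\|x\|\|y\|)\le1$. If $y\in X(\overline K)$ has conjugates $y_1,\dots,y_m$, the product formula applied to the vectors $y_i\wedge y_j$ gives Mahler's inequality
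$$\frac{n_v}{m^2}\sum_{i\ne j}\log\frac1{\operatorname{dist}(y_i,y_j)}\le2h_{\overline H}(y).\tag{2.2}$$
Since $D$ is big, $h_{\overline H}$ is bounded along any small sequence, and the degrees tend to infinity by Northcott's theorem. So every measure in $\mathcal M_v$ has finite logarithmic energy. In particular it has no atoms, and if $d=1$ it gives no mass to polar sets.

## 3. Two comparable functionals

A *height functional* is a linear map $\ell:\mathbf D\to\mathbb R$ that is nonnegative on pseudo-effective divisors and satisfies $\ell(1)=1$. It vanishes on principal divisors. Fix an Archimedean place $v$.

**Proposition 3.1.** *Suppose that condition (6) of Theorem A fails. Then there are a height functional $\ell$ and an invariant probability measure $\nu$ on $X_v^{\rm an}$ with*
$$\ell(\overline D)=\mu(\overline D),\qquad\ell([\varphi])=n_v\int\varphi\,d\nu\quad(\varphi\in C_v),$$
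*which have the following property. For every $\overline A$ on $X$ with $A$ ample and $\overline A-1$ nef, there are a height functional $\ell'$ and a constant $C$ such that:*

* **(a)** *$C^{-1}\ell(\overline N)\le\ell'(\overline N)\le C\ell(\overline N)$ for all nef $\overline N\in\mathbf D$.*
* **(b)** *Suppose $c_1(\overline A_v)$ vanishes on an open set $O$, and let $\varepsilon>0$. If $\psi$ is a continuous invariant function on a modification of $X$, and $\psi\le\varepsilon$ outside the preimage of $O$, then $\ell'([\psi])\le\varepsilon$.*
* **(c)** *If $d=1$, then $\deg N\le C\ell(\overline N)$ for all nef $\overline N$.*

*Proof.* After a shift, $\mu(\overline D)=0$. There are $t_n\to0^+$ with $\rho(\overline D+t_n)=O(t_n)$. By (P4), choose nef $\overline P_n$ with $P_n$ big, with $\overline D+t_n-\overline P_n$ pseudo-effective, and with
$$t_n/2<\mu(\overline P_n)<2t_n,\qquad(\overline P_n^d\cdot(\overline D+t_n))\le2(\overline P_n^{d+1}).$$
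Put $\beta_n=(P_n^d)$ and $\ell_n(\overline E)=(\overline P_n^d\cdot\overline E)/\beta_n$. This is a height functional by (P3). Zhang's inequality gives
$$0\le\ell_n(\overline D+t_n)\le4(d+1)t_n,$$
so $\ell_n(\overline D)\to0$.

For any $\overline E\in\mathbf D$, both $m(\overline D+1)\pm\overline E$ are big for large $m$. Hence $\ell_n(\overline E)$ is bounded. Let $\ell$ be the limit of $\ell_n$ along a fixed nonprincipal ultrafilter. Let $\nu$ be the limit of the pushforwards of $c_1(\overline P_{n,v})^d/\beta_n$.

Given $\overline A$, put $\alpha_n=(P_n^{d-1}A)$ and
$$\ell_n'(\overline E)=\frac{(\overline P_n^{d-1}\cdot\overline A\cdot\overline E)}{\alpha_n},\qquad\gamma_n(E)=\frac{(P_n^{d-1}E)}{\alpha_n}.$$
Siu's inequality gives $\beta_n/\alpha_n\le d\,r(P_n;A)$ [BS, Lemma 3.3]. Also $r(P_n;A)\,r(A;D)\le r(P_n;D)\le\rho(\overline D+t_n)$. Therefore $\beta_n\le C_1t_n\alpha_n$ for some constant $C_1$.

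Let $\overline N$ be nef. The divisors $\overline P_n-t_n/2$ and $\overline A-1$ are pseudo-effective. Intersecting them with $\overline P_n^{d-1}\overline N$ gives
$$\gamma_n(N)\le2C_1\ell_n(\overline N),\qquad\gamma_n(N)\le\ell_n'(\overline N).\tag{3.1}$$
The first estimate, which follows an idea in the proof of [BS, Lemma 7.18], gives (c).

Now apply (2.1) to the triples $(\overline N,\overline A,\overline P_n)$ and $(\overline N,\overline P_n,\overline A)$, and divide by $\alpha_n\beta_n$:
$$\ell_n'(\overline N)\le2\gamma_n(N)\ell_n(\overline A)+2\ell_n(\overline N),$$
$$\ell_n(\overline N)\le2\gamma_n(N)\ell_n(\overline A)+2\ell_n'(\overline N).$$
Since $\ell_n(\overline A)$ is bounded, these inequalities and (3.1) prove (a) for $\ell_n$ and $\ell'_n$, uniformly in $n$.

In particular $\ell_n'(\overline A)$ is bounded. As $\overline A$ is big, $\ell_n'(\overline E)$ is bounded for each $\overline E$. The ultrafilter limit $\ell'$ satisfies (a).

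Finally, $\ell_n'([\psi])$ is $n_v$ times the integral of $\psi$ against the probability measure $c_1(\overline P_{n,v})^{d-1}\wedge c_1(\overline A_v)/\alpha_n$. This measure vanishes over $O$, which proves (b). ∎

## 4. Proof of Theorem A

Put $\overline H'=\overline H+2$.

**Lemma 4.1.** *Let $x\in X_v^{\rm an}$ be a non-algebraic point, $O$ an invariant open neighbourhood of $x$, and $\varepsilon>0$. There is $\chi\in C_v$ such that $0\le\chi\le1$, $\chi=1$ near $x$, $\chi\le\varepsilon$ outside $O$, and $\varepsilon\overline H'-[\chi]$ is nef.*

*Proof.* There is an invariant neighbourhood $O'\subset O$ of $x$ such that $\delta_{y,v}(O')\le\varepsilon$ whenever $h_{\overline H}(y)\le1/\varepsilon$. To see this, suppose $k$ of the $m$ conjugates of $y$ lie in a set of diameter $r$. By (2.2),
$$k(k-1)\log(1/r)\le2m^2/(n_v\varepsilon).$$
For small $r$ this forces $k\le\varepsilon m/2$, unless $m\le4/\varepsilon$. By Northcott's theorem only finitely many $y$ remain, and a small neighbourhood of $x$ avoids their conjugates.

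Let $\lambda(y)=-\sum_{x'}\log\operatorname{dist}(x',y)$, where $x'$ runs over the one or two conjugates of $x$ over $K_v$. Choose $0<\eta\le\varepsilon/2$ with $\eta\lambda\le\varepsilon$ outside $O'$, and put $\chi=\min(1,\eta\lambda)$.

At $v$, the local potentials of $\varepsilon\overline H'-[\chi]$ are maxima of two plurisubharmonic functions. So this divisor is semipositive. Its height at $y$ is at least
$$\varepsilon h_{\overline H}(y)+2\varepsilon-\int\chi\,d\delta_{y,v}.$$
The integral is always at most $1$, and it is at most $2\varepsilon$ if $h_{\overline H}(y)\le1/\varepsilon$. So the height is nonnegative. ∎

The maximum of finitely many adelic divisors is defined by taking the maximum of their Green functions.

**Lemma 4.2.** *Let $f_1,\dots,f_m\in K(X)^\times\otimes\mathbb Q$. Let $\overline B$ and $\chi_j\in C_v$ be such that $\chi_j\ge0$ and each $\overline B-[\chi_j]$ is nef. Then*
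$$\overline N=\max_j\widehat{\operatorname{div}}f_j,\qquad\overline N'=\max_j\big(\widehat{\operatorname{div}}f_j+\overline B-[\chi_j]\big)$$
*are nef elements of $\mathbf D$. Moreover $\overline N+\overline B-\overline N'=[\psi]$ with $0\le\psi\le\max_j\chi_j$.*

*Proof.* Choose $k\ge1$ such that the $f_j^k$ are rational functions. Pass to a normal modification on which $[f_1^{-k}:\dots:f_m^{-k}]$ is a morphism. Then $k\overline N$ represents the pullback of $\mathcal O(1)$ with its canonical metrics, so it is nef. The divisors $\overline F_j=\overline N-\widehat{\operatorname{div}}f_j$ are effective, their supports have no common point, and $\min_jg_{\overline F_j,v}=0$. The last assertion follows with $\psi=\min_j(g_{\overline F_j,v}+\chi_j)$, which is continuous.

At $v$, the potentials of $\overline N'$ are maxima of plurisubharmonic functions. At the other places $\overline N'$ agrees with $\overline N+\overline B$. So $\overline N'$ is semipositive.

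Given an algebraic point $y$, choose $j$ with $y\notin\operatorname{supp}F_j$. Then $\overline N'$ is the sum of the nef divisor $\widehat{\operatorname{div}}f_j+\overline B-[\chi_j]$ and an effective divisor over $F_j$. Hence $h_{\overline N'}(y)\ge0$. ∎

*Proof of Theorem A.* The implications (6)⇒(5)⇒(4)⇒(3)⇒(2)⇒(1) are trivial or are [BS, Theorem 6.17 and Proposition 6.6]. Assume that (1) holds and (6) fails. Normalize $\mu(\overline D)=0$, and take $\ell,\nu$ from Proposition 3.1.

**Step 1: approximation by principal divisors.** Let $\nu_1,\dots,\nu_k\in\mathcal M_v$ be a basis of the span of $\mathcal M_v$. Choose $\theta_1,\dots,\theta_k\in C_v$ dual to this basis. For $\varphi\in C_v$ put
$$\varphi^\circ=\varphi-\sum_i\nu_i(\varphi)\theta_i.$$
Every measure in $\mathcal M_v$ annihilates $\varphi^\circ$. By (P1), $\mu(m\overline D\pm[\varphi^\circ])\to0$ as $m\to\infty$.

Let $\eta>0$. By (P2), both $m\overline D\pm[\varphi^\circ]+\eta$ are big for large $m$. Applying $\ell$ and letting $\eta\to0$ gives $\ell([\varphi^\circ])=0$. So $\nu$ is a linear combination of the $\nu_i$, and has no atoms.

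By (P2) again, for large $m$ there are effective divisors
$$\overline E'=m\overline D-[\varphi^\circ]+\eta+\widehat{\operatorname{div}}f',\qquad\overline E''=m\overline D+\eta+\widehat{\operatorname{div}}f''.$$
They satisfy
$$\widehat{\operatorname{div}}(f'/f'')-[\varphi^\circ]=\overline E'-\overline E'',\qquad\ell(\overline E')=\ell(\overline E'')=\eta.\tag{4.1}$$

**Step 2: choice of $\ell'$.** Permute the homogeneous coordinates and multiply one of them by a large integer, so that
$$O=\{|y_0|_v>\max_{i>0}|y_i|_v\}$$
meets the support of $\nu$. Let $\overline A-1$ be a hyperplane section with the canonical metrics in these coordinates. Then $c_1(\overline A_v)$ vanishes on $O$. Take $\ell'$ and $C$ from Proposition 3.1.

The algebraic points are countable and $\nu$ has no atoms. So there is a compact set $\Sigma\subset O$ of non-algebraic points with $c_0:=n_v\nu(\Sigma)>0$.

**Step 3: the contradiction.** Let $\varepsilon>0$. For each $x\in\Sigma$ take $\chi_x$ from Lemma 4.1. Since the $\nu_i$ have no atoms, there is $\varphi_x\in C_v$ with
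$$0\le\varphi_x\le\chi_x,\qquad\varphi_x=1\text{ near }x,\qquad\|\varphi_x-\varphi_x^\circ\|_\infty\le\varepsilon.$$
Select finitely many of these pairs $(\varphi_j,\chi_j)$ so that $\max_j\varphi_j=1$ on $\Sigma$.

Apply (4.1) to each $\varphi_j$ with $\eta$ small. Let $\overline E$ be the sum of the constant $\varepsilon$ and all the resulting divisors $\overline E',\overline E''$. We obtain $f_j\in K(X)^\times\otimes\mathbb Q$ with
$$-\overline E\le\widehat{\operatorname{div}}f_j-[\varphi_j]\le\overline E\quad\text{for all }j,\qquad\ell(\overline E)\le2\varepsilon.$$

Form the nef divisors $\overline N,\overline N'$ of Lemma 4.2 with $\overline B=\varepsilon\overline H'$. Then $\overline N\ge[\max_j\varphi_j]-\overline E$. Since $\varphi_j\le\chi_j$, we also have $\overline N'\le\overline E+\varepsilon\overline H'$. Hence
$$\ell(\overline N)\ge c_0-2\varepsilon,\qquad\ell(\overline N')\le\varepsilon\big(2+\ell(\overline H')\big).$$
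Outside $O$ we have $\psi\le\varepsilon$. So Proposition 3.1(b) gives $\ell'(\overline N)\le\ell'(\overline N')+\varepsilon$. Using Proposition 3.1(a) twice,
$$c_0-2\varepsilon\le C\ell'(\overline N)\le C^2\varepsilon\big(2+\ell(\overline H')\big)+C\varepsilon.$$
This is false for small $\varepsilon$. ∎

*Proof of Corollary B.* (1) The function $\varphi\mapsto\mu(\overline D+[\varphi])$ is concave and continuous on $\mathcal B$. By Mazur's theorem [Ph, Theorem 1.20] it is Gateaux differentiable on a dense $G_\delta$ set. At such a point, (P1) shows that all limit measures at $v$ agree on $\mathcal B$. They are therefore equal, and Theorem A applies.

(2) The essential minimum is invariant under $\pi^*$, so condition (4) descends from $X'$ to $X$. Nef approximations pull back, so $\rho(\pi^*\overline B)\ge\rho(\overline B)$ and condition (5) lifts from $X$ to $X'$. ∎

**Example 4.3.** On $\mathbb P^1_{\mathbb Q}$, give the point at infinity the Green function $\log^+|z/2|$ at the real place and $\log^+|z|$ at the others. At one prime $p$, add a function $\varphi\in C_p$ that is nonnegative and vanishes only at the Gauss point. Such a function exists because the Berkovich line over $\mathbb C_p$ is metrizable.

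The height is nonnegative. If $\zeta_n$ is a primitive $n$-th root of unity, both $\zeta_n$ and $1+\zeta_n$ equidistribute to the Gauss point at $p$. So $\mu=0$ and both sequences are small. Every small sequence has $\int\varphi\,d\delta_{x_n,p}\to0$, so equidistribution holds at $p$. It fails at the real place.

## 5. What failure means on a curve

From now on $X$ is a smooth, projective, geometrically connected curve.

Call a positive Radon measure on a Riemann surface *sparse* if it has the form $\sum a_k\delta_{z_k}$, with $z_k$ distinct and $a_k>0$, and
$$\sum_{z_k\in F}\frac1{\log(2+1/a_k)}<\infty$$
for every compact set $F$. Then $\sum_{z_k\in F}a_k^\theta<\infty$ for all $\theta>0$.

Fix an adelic metric on the tangent bundle $T_X$, and a large finite set of places $\mathfrak S$ containing the Archimedean ones. For each place $w$ and each $z\in X(\mathbb C_w)$, choose an open disc around $z$ with a coordinate $t_z$ that maps it onto the open unit disc and vanishes at $z$.

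* For $w\notin\mathfrak S$, take the residue discs of a smooth model, so that $\|dt_z(z)\|=1$.
* For $w\in\mathfrak S$, require that $\|dt_z(z)\|$ be bounded and that $|t_z|$ be Galois equivariant. Such discs exist by the implicit function theorem, with $t_z$ a fixed large multiple of $f-f(z)$ for a suitable ratio $f$ of homogeneous coordinates.

An adelic divisor $\overline D$ is *Hölder* if these choices can be made so that two conditions hold. Outside $\mathfrak S$, it comes from the smooth model. For $w\in\mathfrak S$, the bundle $\mathcal O(D)$ has on each disc a generator $e$ with
$$\big|\log\|e\|\big|\le C_0|t_z|^\alpha,$$
where $C_0,\alpha>0$ are fixed.

Let $\deg D>0$ and $\mu=\mu(\overline D)$. By (P2), choose
$$\overline E_n=\overline D-\mu+\tfrac1n+\widehat{\operatorname{div}}f_n\ge0.$$
Fix an Archimedean place $v$, and put $u_n=-g_{\overline E_n,v}\le0$.

**Proposition 5.1.** *Suppose $\overline D$ is Hölder and does not equidistribute. Then the divisors $E_n$, viewed as measures on $X_v^{\rm an}$, converge in total variation to a sparse measure $\sigma$. A subsequence of $(u_n)$ converges in $L^1$ to an upper semicontinuous function $u\le0$ with*
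$$dd^cu=\sigma-c_1(\overline D_v),$$
*and the set $\{u=0\}$ is not polar.*

*Proof.* Fix $\overline A$ and take $\ell,C$ from Proposition 3.1. Note that $\ell(\overline E_n)=1/n$.

*Convergence of $E_n$.* The divisor $\max(\widehat{\operatorname{div}}(f_n/f_m),0)$ is nef and is at most $\overline E_n+1/m$. By Proposition 3.1(c),
$$\deg(E_n-E_m)^+\le C(1/n+1/m).$$
So $(E_n)$ converges in the $\ell^1$ norm to a sum $\sum_Za_ZZ$ over closed points.

*Sparseness.* Fix $Z$ with $a=a_Z>0$. For large $n$, the multiplicity of $E_n$ at $Z$ is at least $a/2$. Let $w\in\mathfrak S$, $z\in Z(\mathbb C_w)$ and $0<r\le1$. The Schwarz lemma on $\{|t_z|<r\}$ gives there
$$g_{\overline E_n,w}\ge\frac a2\log\frac r{|t_z|}-2C_0r^\alpha.$$
Take $r=\min(1,(a/4C_0)^{1/\alpha})$ and put $r_w=r/\mathrm e$. Since $g_{\overline E_n,w}\ge0$, we get
$$g_{\overline E_n,w}\ge\frac a2\log^+\frac{r_w}{|t_z|}.$$
The same inequality holds for $w\notin\mathfrak S$ with $r_w=1$.

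Let $\overline Z$ be $Z$ with the Green functions
$$\sum_{z\in Z(\mathbb C_w)}\log^+\frac{r_w}{|t_z|},$$
each term being extended by zero outside its disc. Outside $\mathfrak S$ these are the Green functions of the closure of $Z$ in the model. The divisor $\overline Z$ is effective. It is semipositive, since its Green functions are subharmonic off $Z$. We have shown that $\overline Z\le(2\deg Z/a)\overline E_n$ for large $n$. Hence
$$\ell(\overline Z)=0.$$

For $x\notin Z$ we have $h_{\overline Z}(x)\ge0$. For $x\in Z$ we use the adjunction isomorphism $\mathcal O(Z)|_Z\simeq T_X|_Z$. The vector $\partial/\partial t_z$ has norm at most $1/r_w$ in the metric of $\overline Z$. In the metric of $T_X$ its norm is bounded below, and equals $1$ outside $\mathfrak S$. Since $h_{\overline A}\ge1$ and $A$ is ample,
$$h_{\overline Z}(x)\ge h_{T_X}(x)-C_1\log(2+1/a)\ge-C_2\log(2+1/a)\,h_{\overline A}(x),$$
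with constants independent of $Z$.

It follows that, for every finite set $\mathcal Z$ of such closed points, the divisor
$$\overline N=C_2\overline A+\sum_{Z\in\mathcal Z}\frac{\overline Z}{\log(2+1/a_Z)}$$
is nef. Proposition 3.1(c) gives
$$\sum_{Z\in\mathcal Z}\frac{\deg Z}{\log(2+1/a_Z)}\le C\ell(\overline N)=CC_2\,\ell(\overline A).$$
So $\sigma$ is sparse.

*The set $\{u=0\}$.* Take any $\nu_0\in\mathcal M_v$. Along a small sequence, $h_{\overline E_n}$ tends to $1/n$. By semicontinuity, $n_v\int u_n\,d\nu_0\ge-1/n$.

By the compactness theorem for subharmonic functions, a subsequence of $(u_n)$ converges in $L^1$ to a function $u\le0$ as stated, with $\limsup u_n\le u$ everywhere. Fatou's lemma gives $u=0$ almost everywhere for $\nu_0$. Since $\nu_0$ has finite energy, $\{u=0\}$ is not polar. ∎

## 6. Potentials of sparse measures

The *fine topology* of $\mathbb C$ is the coarsest one that makes all subharmonic functions continuous. A set is *non-thin* at $x$ if it meets every punctured fine neighbourhood of $x$. We use these classical facts [AG, Chapter 7], [F1].

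* Every fine neighbourhood of $x$ contains arbitrarily small circles centred at $x$.
* Polar sets are thin everywhere. Any set is non-thin at all of its points outside a polar set.
* The fine topology is locally connected. A domain minus a polar set is finely open and finely connected.

A function on a finely open set is *finely holomorphic* if, on a fine neighbourhood of each point, it agrees with a $C^1$ function whose $\bar\partial$-derivative vanishes there. We use the following theorems of Fuglede [F2, F3].

* Finely holomorphic functions are continuous for the fine topologies on source and target. Their compositions are finely holomorphic.
* A nonzero finely holomorphic function on a fine domain has at most countably many zeros.

Let $U$ be subharmonic with $dd^cU$ sparse. Locally $U=\sum a_k\log|z-z_k|+\text{harmonic}$. The distribution $2\,\partial U/\partial z$ is then the locally integrable function
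$$R(z)=\sum_k\frac{a_k}{z-z_k}+\text{holomorphic}.$$

**Lemma 6.1.** *There is a polar set $\Pi\subset\operatorname{supp}dd^cU$ with the following property. Each $x\notin\Pi$ has a finely open neighbourhood $V$ on which this series converges uniformly, and there is a $C^2$ function $\widetilde U$ near $x$ such that*
$$\widetilde U=U,\qquad2\,\partial\widetilde U/\partial z=R,\qquad\Delta\widetilde U=0\qquad\text{on }V.$$
*In particular, $R$ is finely holomorphic off $\Pi$.*

*Proof.* We may work in a relatively compact disc of diameter less than $1$. The function
$$p(z)=\sum_k\frac{\log|z-z_k|}{\log(2+1/a_k)}$$
is subharmonic, and all its terms are negative. Let $\Pi=\{p=-\infty\}$, and let $B_k$ be the closed disc with centre $z_k$ and radius $a_k^{1/3}$.

Let $x\notin\Pi$. For $k_0$ large, the tail $p_0=\sum_{k>k_0}$ satisfies $p_0(x)>-1/5$, while $p_0\le-1/4$ on $B_k$ for every $k>k_0$. Let $V$ be the intersection of $\{p_0>-1/5\}$ with a small disc about $x$. It is finely open and misses these $B_k$. So the series for $R$ converges uniformly on $V$.

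For $k>k_0$, smooth $\log|z-z_k|$ inside $B_k$ using one fixed rescaled profile. The $k$-th term of $U$ then has $C^2$ norm $O(a_k^{1/3})$. These norms are summable, and the sum is $\widetilde U$. ∎

**Lemma 6.2.** *Let $U$ be subharmonic, with $dd^cU$ sparse, on a domain symmetric about $\mathbb R$. If $U$ vanishes on a non-polar subset $F$ of $\mathbb R$, then $U(z)+U(\bar z)=0$ identically. In particular, $U$ is harmonic.*

*Proof.* Outside a polar set, each $x\in F$ is a limit of other points of $F\cap V$, with $V$ as in Lemma 6.1. So the derivative of $\widetilde U$ along $\mathbb R$ vanishes at $x$. This says that $\operatorname{Re}R(x)=0$.

Thus $R(z)+\overline{R(\bar z)}$ is finely holomorphic off a polar set and has uncountably many zeros. It therefore vanishes identically. It represents $2\partial_z(U(z)+U(\bar z))$, so $U(z)+U(\bar z)$ is constant. The constant is $0$, as one sees on $F$. ∎

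**Lemma 6.3.** *Let $U_1,U_2$ be subharmonic near $0$, with sparse measures $\sigma_i=dd^cU_i$. Let $R_i,\Pi_i$ be as above, and assume $0\notin\Pi_1\cup\Pi_2$. Let $G$ be holomorphic near $(0,0)$ with $G_{ts}(0,0)\neq0$, and put*
$$\mathcal C=\{(t,s):\ t\notin\Pi_1,\ s\notin\Pi_2,\ R_1(t)=G_t(t,s),\ R_2(s)=G_s(t,s)\}.$$
*Suppose that, for every neighbourhood $\mathcal N$ of $(0,0)$, the first projection of $\mathcal C\cap\mathcal N$ is non-thin at $0$. Then $U_1$ and $U_2$ are harmonic near $0$, and near $(0,0)$ the set $\mathcal C$ is a smooth complex curve through $(0,0)$.*

*Proof.* Take $V_i,\widetilde U_i$ from Lemma 6.1 at $0$, and put $\widetilde R_i=2\,\partial\widetilde U_i/\partial z$. There are points of $\mathcal C$ tending to $(0,0)$ with $t\in V_1$. So $\widetilde R_1(0)=G_t(0,0)$.

By the implicit function theorem, near $(0,0)$ the equation $\widetilde R_1(t)=G_t(t,s)$ is equivalent to $s=S(t)$. Here $S$ is a holomorphic function of $(t,\widetilde R_1(t))$, and $S(0)=0$. So $S$ is $C^1$, and is finely holomorphic on a fine neighbourhood of $0$.

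Consider $f(t)=R_2(S(t))-G_s(t,S(t))$. It is finely holomorphic on a fine domain $V\subset V_1\cap S^{-1}(V_2)$ containing $0$. Its zero set is non-thin at $0$, hence uncountable. So $f=0$ on $V$.

Differentiating at $0$ gives
$$\big(R_2'(0)-G_{ss}(0,0)\big)S'(0)=G_{ts}(0,0)\ne0.$$
Hence $S$ is an orientation-preserving local diffeomorphism. Let $\Gamma\subset V$ be a small circle about $0$. Then
$$0=\oint_\Gamma d\big(G(t,S(t))\big)=\oint_\Gamma R_1\,dt+\oint_{S(\Gamma)}R_2\,ds=2\pi i\,\big(\sigma_1(\operatorname{int}\Gamma)+\sigma_2(\operatorname{int}S(\Gamma))\big).$$
Both measures are positive, so both vanish near $0$. Thus $R_1$ and $R_2$ are holomorphic near $0$, and we may take $\widetilde R_i=R_i$. Then $S$ and $f$ are holomorphic, $f$ vanishes identically, and $\mathcal C$ is locally the graph of $S$. ∎

## 7. Proof of Theorem C

### 7.1. Heights on the line

Let $g$ be a continuous function on $\mathbb C$, invariant under conjugation, with $g(z)\sim m\log|z|$ at infinity for an integer $m\ge1$. Put
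$$h_g(x)=\frac1{\deg x}\Big(m\log c(x)+\sum_{x'\text{ conjugate to }x}g(x')\Big).$$
Suppose that $g-m\log^+|z|$ extends to a Hölder function on $\mathbb P^1(\mathbb C)$. Then $h_g$ is the height of a Hölder adelic divisor $\overline D_g$ on $\mathbb P^1_{\mathbb Q}$ that is canonical at the finite places. In the notation of Section 5,
$$U_n:=u_n+g=\frac1{k_n}\log|Q_n|+\mu-\frac1n,\qquad0\neq Q_n\in\mathbb Z[z],\quad\deg Q_n\le mk_n.\tag{7.1}$$

If $\overline D_g$ does not equidistribute, Proposition 5.1 gives a subharmonic function $U=u+g$ on $\mathbb C$ such that
$$U\le g,\qquad dd^cU\text{ is sparse},\qquad\{U=g\}\text{ is not polar},\qquad\int_0^1U(e^{2\pi i\theta})\,d\theta\ge\mu.\tag{7.2}$$
The last inequality follows from Fatou's lemma, because each $Q_n$ has Mahler measure at least $1$.

Suppose also that $g$ is harmonic outside a set $L$ that is a segment or a finite union of circles. Then $\{U=g\}\cap L$ is not polar. Indeed, suppose $U=g$ at a point off $L$. By the maximum principle $U=g$ on a component of $\mathbb C\setminus L$, and by semicontinuity also on its boundary.

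**The Zhang–Zagier height (3).** Take $g=\log^+|z|+\log^+|1-z|$. Here $\mu>0$ by the theorem of Zhang and Zagier [Za]. Suppose that equidistribution fails.

The substitution $z\mapsto1-z$ preserves $g$ and $\mathbb Z[z]$. So we may assume that $U=g$ on a non-polar subset of the unit circle. Then, for some $\epsilon\in\{0,1\}$, the function $U-\epsilon\log|1-z|$ vanishes on a non-polar subset of that circle.

Apply Lemma 6.2 on $\mathbb C\setminus\{0,1\}$, after a Möbius transformation sending the circle to the real line and $1$ to $\infty$. It shows that $U$ is harmonic off $\{0,1\}$. Since $U\le g$,
$$U=a\log|z|+b\log|1-z|+c$$
for some constants $a,b,c$. By (7.2), $c\ge\mu>0$. But $c=U(e^{i\pi/3})\le g(e^{i\pi/3})=0$, a contradiction.

**The trace problem (4).** Take the Marchenko–Pastur potential
$$g(z)=\frac1\pi\int_0^{12}\log|1-z/y|\,\sqrt{\frac{12-y}{y}}\;dy.$$
It has $m=6$ and satisfies $2\,\partial g/\partial z=1-\sqrt{1-12/z}$ off $[0,12]$. So $g$ is Hölder, $g(x)=x$ on $[0,12]$, and $g(x)\le x$ for $x\ge12$. In particular $h_g(x)\le\operatorname{tr}(x)/\deg x$ for totally positive algebraic integers.

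Smith [Sm] proved that $\lambda_{\rm SSS}$ is the supremum of the $\lambda>0$ for which some inequality
$$x\ge\lambda+\sum_{i=1}^Nb_i\log|P_i(x)|\qquad(x>0)$$
holds with $b_i>0$ and nonzero $P_i\in\mathbb Z[x]$. Integrate such an inequality against the equilibrium measure of $[0,8]$. This gives $\sum b_i\deg P_i\le4/\log2<6$.

By the maximum principle, $\lambda+\sum b_i\log|P_i|\le g$ on $\mathbb C$. By the product formula, $h_g\ge\lambda$ away from the roots of the $P_i$. Hence $\mu(\overline D_g)\ge\lambda_{\rm SSS}$, and the sequences in (4) are small for $\overline D_g$.

If $\overline D_g$ did not equidistribute, Lemma 6.2 applied to $U-\operatorname{Re}z$ would give $U(x)=x$ for all real $x$. This contradicts $U\le g$.

**The integer Chebyshev problem (5).** Let $g$ be the Green function of $[0,1]$ with pole at infinity. Then $e^{-\mu}$ is the integer Chebyshev constant [QY], which is less than $1$. So $\mu>0$ and the sequences in (5) are small. If equidistribution failed, Lemma 6.2 would give $U(z)+U(\bar z)=0$. This contradicts the last inequality in (7.2).

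### 7.2. Reduction for the Faltings height

The stable Faltings height is $\frac1{12}h_{g_F}$, where
$$g_F(j(\tau))=-\log\big(|\Delta(\tau)|(4\pi\operatorname{Im}\tau)^6\big);$$
see [BMR]. The function $g_F$ is locally Hölder, and $g_F(z)=\log|z|-6\log\log|z|+O(1)$ at infinity. We first remove this singularity.

For $T\ge0$ put $g_T=\max(g_F,\log|z|-T)$. This defines a Hölder divisor. Its essential minimum $\mu_T$ lies between $\inf g_F$ and $\mu_0$. Choose $r_0>1$ and $0<\theta<1$ with
$$\max_{|z|=r_0}g_F-\inf g_F+1\le\theta\log r_0.$$

For large $T$ we have $g_T=g_F$ on $|z|\le r_0$. The polynomials in (7.1) then satisfy $|Q_n|\le r_0^{\theta k_n}$ on $|z|=r_0$. Their leading coefficients are nonzero integers, so $\deg Q_n\le\theta k_n$. By the maximum principle,
$$U_n\le\theta\log|z|+\mu_0\qquad(|z|\ge r_0).$$

The set $\{g_T\neq g_F\}$ recedes to infinity as $T\to\infty$. On it, $2g_F-g_T\ge\log|z|-12\log\log|z|-O(1)$. So we can fix $T$ large enough that
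$$U_n\le2g_F-g_T\le g_F\qquad\text{on }\mathbb C,\text{ for all }n.$$
By the product formula, $2h_{g_F}-h_{g_T}\ge\mu_T-1/n$ away from the roots of $Q_n$. The essential minimum of $h_{g_F}$ is at most $\mu_T$. Hence every sequence in (2) has $\limsup h_{g_T}\le\mu_T$, so it is small for $\overline D_{g_T}$.

It remains to show that $\overline D_{g_T}$ equidistributes. Suppose not, take $U$ from (7.2), and now put $u=U-g_F$. Then $u\le0$, and $\{u=0\}$ is not polar. Moreover $\sigma(\{\infty\})\ge1-\theta>0$.

### 7.3. The Néron–Tate and Faltings heights

The divisor in case (1) is Hölder. The canonical metric is smooth at the Archimedean places and is a model metric at almost all finite places. At the remaining places, its logarithm differs from that of a model metric by Tate's series $\sum_{n\geq 0}4^{-n}\psi\circ[2^n]$, where $\psi$ is a model function. For a projective distance on $\mathcal A(\mathbb C_w)$, the map $[2]$ is Lipschitz and $\psi$ is constant on balls of a fixed radius. So the series is Hölder.

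Suppose that equidistribution fails in case (1) or (2). We treat both cases together, with the following data.

* **Case (1).** Take $u,\sigma$ from Proposition 5.1, and let $o$ be an atom of $\sigma$. Write $\mathcal A(\mathbb C)=\mathbb C^g/\Lambda$, with curvature form $dd^c\frac12\langle z,z\rangle$. Put $Y=X(\mathbb C)\times_{\mathcal A(\mathbb C)}\mathbb C^g$, with projections $\pi$ and $z$. Put $G(t,s)=\langle z(t),z(s)\rangle$.
* **Case (2).** Take $u,\sigma$ from §7.2, and let $o=\infty$. Put $Y=\mathbb H$, $\Lambda=\mathrm{PSL}_2(\mathbb Z)$, $\pi=j$ and $G(t,s)=-12\log\frac{t-\bar s}{2i}$.

Let $\overline Y$ be the conjugate Riemann surface, so that $G$ is holomorphic on $Y\times\overline Y$. Put $\phi(t)=\frac12G(t,t)$. In both cases $U_Y=u\circ\pi+\phi$ is subharmonic with sparse Riesz measure. Let $\Pi\subset Y$ be the polar set of Lemma 6.1, enlarged to be $\Lambda$-invariant.

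The *diastasis* is the $\Lambda$-invariant function
$$\kappa(t,s)=\phi(t)+\phi(s)-\operatorname{Re}G(t,s).$$
It equals $\frac12\|z(t)-z(s)\|^2$ in case (1) and $12\log\cosh(\frac12d_{\rm hyp}(t,s))$ in case (2). Let $\mathcal C$ be the set of critical points, with $t,s\notin\Pi$, of
$$u(\pi t)+u(\pi s)+\kappa(t,s)=U_Y(t)+U_Y(s)-\operatorname{Re}G(t,s).$$
Derivatives are understood as in Lemma 6.1. The set $\mathcal C$ is $\Lambda$-invariant, and in local coordinates it is the set considered in Lemma 6.3.

**Step 1: a barrier around $o$.** Let $\zeta$ be a coordinate centred at $o$. We claim that there are arbitrarily small $r>0$ such that
$$\kappa(t,s)\ge1/r\quad\text{whenever }(t,s)\in\mathcal C\text{ and }\pi t\text{ or }\pi s\text{ lies on }\{|\zeta|=r\}.\tag{7.3}$$

Near $o$ we have
$$u=a\log|\zeta|+\sum a_k\log|\zeta-\zeta_k|+b,$$
with $a>0$ and $\zeta_k\ne0$. The function $b$ is smooth in case (1), and is $6\log\operatorname{Im}\tau$ plus a smooth function in case (2). In both cases $\partial b/\partial\zeta=o(1/|\zeta|)$.

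Put $M(r)=\sum a_k/\big|r-|\zeta_k|\big|$. Then
$$\frac1\eta\int_\eta^{2\eta}\sqrt{\eta M(r)}\,dr\le\sum_k\sqrt{a_k}\cdot\frac1\eta\int_\eta^{2\eta}\sqrt{\frac\eta{\big|r-|\zeta_k|\big|}}\,dr.$$
The averages on the right are uniformly bounded, and each tends to $0$ with $\eta$. Since $\sum\sqrt{a_k}<\infty$, there is a sequence $r\to0$ along which $rM(r)\to0$.

On these circles $|\partial u/\partial\zeta|\ge a/4r$ once $r$ is small. At a point of $\mathcal C$, the same bound therefore holds for $|\partial\kappa/\partial\zeta|$. In case (1), $|\partial\kappa/\partial\zeta|=O(\sqrt\kappa)$, which proves (7.3). In case (2), $\kappa$ has bounded hyperbolic gradient, so $|\partial\kappa/\partial\zeta|=O(1/(r\log(1/r)))$. There are then no such points of $\mathcal C$, and (7.3) holds vacuously.

**Step 2: a plurisubharmonic function.** Choose a quasi-subharmonic function $p\le0$ on $X(\mathbb C)$, not identically $-\infty$, with $p=-\infty$ on the polar set $\pi(\Pi)$. For $\pi t,\pi s\neq o$, put
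$$\Psi(t,s)=(p+q)(\pi t)+(p+q)(\pi s)-\kappa(t,s)+\log\|G_{ts}\|.$$

In case (1), $G_{ts}\,dt\wedge ds$ descends to a nonzero holomorphic $2$-form on $X(\mathbb C)\times\overline{X(\mathbb C)}$. We take its norm for a smooth metric. We let $q$ be a large multiple of a Green function with pole $+\infty$ at $o$ and strictly positive curvature.

In case (2), $G_{ts}$ never vanishes and we omit the last term. We take $q=2g_F+C\log(1+|z|^2)$ with $C$ large.

With these choices, $\Psi$ is $\Lambda$-invariant and strictly plurisubharmonic. Where $\pi t$ and $\pi s$ lie outside the disc $\{|\zeta|<r\}$, it satisfies
$$\Psi\le C'\log(1/r)-\kappa,\tag{7.4}$$
with $C'$ independent of the small number $r$. Wherever $\Psi>-\infty$, we have $t,s\notin\Pi$ and $G_{ts}\ne0$.

**Step 3: a complex curve in $\mathcal C$.** Let $F=\{u\circ\pi=0\}\setminus\Pi$, which is not polar. At each $t\in F$ the function $U_Y-\phi$ attains its maximum. Fine neighbourhoods contain arbitrarily small circles, so Lemma 6.1 shows that its derivative vanishes there. Hence $(t,t)\in\mathcal C$.

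Choose $x\in F$ such that $F$ is non-thin at $x$ and $\Psi(x,x)>-\infty$. Let $\Omega\subset Y$ be the open set where $U_Y$ is harmonic, and let $\mathcal C^\circ$ be the set of $(t,s)\in\mathcal C$ with $t,s\in\Omega$. It is an analytic subset of that open set of $Y\times\overline Y$. By Lemma 6.3, $(x,x)\in\mathcal C^\circ$, and $\mathcal C^\circ$ is a smooth curve near this point. Let $W$ be its irreducible component through $(x,x)$.

**Step 4: the maximum principle.** Choose $r$ as in (7.3), so small that $\pi x$ lies outside $\{|\zeta|\le r\}$ and
$$C'\log(1/r)-1/r<\Psi(x,x).$$
Let $W_r$ be the set of points $(t,s)$ in the closure of $\Lambda W$ for which $\pi t$ and $\pi s$ lie outside $\{|\zeta|<r\}$. The function $\kappa$ is proper on $W_r/\Lambda$. By (7.4), the upper semicontinuous function $\Psi$ attains its maximum on $W_r$ at some point $(t_0,s_0)$. This maximum is at least $\Psi(x,x)$. So $t_0,s_0\notin\Pi$ and $G_{ts}(t_0,s_0)\neq0$.

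We check the hypothesis of Lemma 6.3 at $(t_0,s_0)$. A sufficiently small closed bidisc $\mathcal N$ about this point contains no translate of $W$. Indeed, $W$ has a point outside the orbit of $(t_0,s_0)$, and orbits are closed and discrete.

Since $W$ is path connected, there are paths in $\Lambda W\cap\mathcal N$ that start arbitrarily near $(t_0,s_0)$ and end on $\partial\mathcal N$. So one of the two projections of $\mathcal C\cap\mathcal N$ meets every small circle about the centre, and is therefore non-thin there. The same projection has this property for arbitrarily small $\mathcal N$. Thus Lemma 6.3 applies, after exchanging the variables if necessary.

Consequently $\mathcal C$ is, near $(t_0,s_0)$, a smooth complex curve through that point, and it lies in $\mathcal C^\circ$. This piece of curve meets a translate of $W$, so it is contained in that translate.

By (7.3), (7.4) and the choice of $r$, neither $\pi t_0$ nor $\pi s_0$ lies on $\{|\zeta|=r\}$. So $\Psi$ has a finite local maximum on a smooth complex curve. This contradicts strict plurisubharmonicity. Cases (1) and (2) follow, and Theorem C is proved. ∎
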